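\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\qed}{\hbox{\rule[-2pt]{3pt}{6pt}}\medskip}
\newcommand{\pf}{\noindent{\it Proof.}\quad}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\bP{{\bf P}}
\def\E{{\bf E}}
\def\one{{\bf 1}}
\def\cH{{\cal H}}
\def\cD{{\cal D}}
\def\fH{\mathfrak{H}}
\def\fM{\mathfrak{M}}
\def\dist{{\rm dist}}

\begin{document}

\title{\bf Glauber Dynamics of Lozenge and Domino Tilings\\
and the Edwards--Wilkinson Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A lozenge or domino tiling of the plane is a system of noncolliding lattice paths, and its Glauber dynamics moves the paths by one elementary flip at a time. We prove that, in the Gibbs state of any non-extremal slope, the diffusively rescaled height function converges to the stationary solution of the Edwards--Wilkinson equation. The flip rates can be any positive, local and reversible ones, and the mobility is given by the Green--Kubo variational formula. The proof follows the response of the system to one flip. After a cancellation of signs, this response has a positive but non-conservative transition kernel, whose $h$-transform is diffusive. The determinantal structure and the interlacing of the paths identify the diffusion matrix. No spectral gap estimate is used.
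\end{abstract}

\section{INTRODUCTION}

The subject of this paper is the equilibrium motion of a random surface whose level lines are infinitely many noncolliding lattice paths. Such a surface is the height function of a tiling by lozenges or by dominoes. In the {\it Glauber dynamics} the height at a site goes up or down by one whenever this causes no collision. For lozenges this is the zero-temperature dynamics of a tilted interface in the three-dimensional Ising model \cite{CMT12}. For both kinds of tiles the generator is, up to sign, the Hamiltonian of the quantum dimer model at the Rokhsar--Kivelson point \cite{RK88,Hen97}.

The linear response theory of Spohn \cite{Spo93} and the Langevin description of Henley \cite{Hen97} predict that, on distances $N$ and times $N^2$, the height fluctuations obey the Edwards--Wilkinson equation \cite{EW82}
\begin{equation}
\frac{\partial X}{\partial t}
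=\mu\sum_{i,j=1}^2\sigma_{ij}\frac{\partial^2X}{\partial x_i\partial x_j}
+\sqrt{2\mu}\,\dot W .
\label{EW}
\end{equation}
Here $\dot W$ is a space-time white noise, $(\sigma_{ij})$ is the equilibrium stiffness, and $\mu>0$ is the mobility. We prove this prediction.

\subsection{Observations on a Single Path}

Let $h:\Z\to\R$ have increments $\pm1/2$. Raise each local minimum by one, and lower each local maximum by one, at unit rate. There are two ways to see that this path moves diffusively.
\begin{description}
\item{(i)}\quad The drift of $h(x)$ equals $h(x+1)+h(x-1)-2h(x)$, so the mean height solves the discrete heat equation.
\item{(ii)}\quad Regard a flip as a path with a marked local minimum $x$. For each of the two neighbors of $x$, exactly one of the following holds: it can be raised just after $x$, or it could have been raised just before $x$. Handing the mark to a neighbor in this way defines a simple random walk. The computation in Section 3.1 shows that this walk transports the differences $F(h+1_x)-F(h)$ of an observable $F$.
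\end{description}
For noncolliding paths (i) fails, because the drift is not even a discrete gradient. Description (ii) survives with one change. The number of ways to hand over the mark now depends on the configuration, so the walk is weighted by a potential of both signs and does not conserve mass.

\subsection{Earlier Work}

For real-valued heights with a uniformly convex interaction, Giacomin, Olla and Spohn \cite{GOS01} derived (\ref{EW}). They used the random walk representation of Helffer and Sj\"ostrand \cite{HS94}, which Naddaf and Spencer \cite{NS97} had applied to the static problem. That argument differentiates with respect to the heights and uses uniform ellipticity.

For tilings, Luby, Randall and Sinclair \cite{LRS01} introduced a modified dynamics in which whole columns of sites move at specially chosen rates. This restores part of (i). Wilson \cite{Wil04} used that property to bound the mixing time, and Laslier and Toninelli \cite{LT18} proved a hydrodynamic limit for the modified dynamics.For the Glauber dynamics itself, mixing times of order $N^{2+o(1)}$ are known for nearly planar boundary heights \cite{CMT12,LT15} and for lozenge domains without frozen regions \cite{LT23}. The hexagon has recently been treated in \cite{AT26}; see \cite{Ton18} for a survey. These results give the exponent of the time scale but no limit process. To our knowledge the limit (\ref{EW}) has remained open for both kinds of tiles, at every slope.

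\subsection{Harmonic Transform and Determinantal Structure}

Our argument resembles the scheme by which Katori and Tanemura \cite{KT07} treat noncolliding Brownian motion. That scheme has three stages. An antisymmetric expression, the Karlin--McGregor determinant, turns out to be a positive kernel which loses mass. A positive harmonic function is extracted from the mass remaining at large times, and Doob's $h$-transform gives a conservative process. Correlations are then computed from a kernel built on a spectral projection.

Here the antisymmetric objects are one-forms on the graph of flips. Section 2 introduces the model and computes the static covariance from the spectral projection. In Section 3 we show that one-forms evolve by a positive kernel, that this kernel has at most one harmonic function up to a factor, and that its $h$-transform is diffusive (Proposition \ref{prop:hom}). In Section 4 we show that the harmonic function exists and identify the diffusion matrix (Theorem \ref{thm:disp}). The main result, convergence to (\ref{EW}) for general flip rates, is Theorem \ref{thm:main}. Some remaining problems are listed in Section 6.

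\section{TILINGS AND DETERMINANTAL PROCESSES}

\subsection{Height Functions and Flips}

Let $e_1,e_2$ be the standard basis of $\Z^2$. We use two directed planar graphs with vertex set $V$, in which every face is a directed cycle of length $q$.
\begin{description}
\item{\it Lozenges} ($q=3$). $V=\Z^2$, with arrows from $x$ to $x+e_1$, $x+e_2$ and $x-e_1-e_2$.
\item{\it Dominoes} ($q=4$). $V=\Z^2\cup(\Z^2+(\frac12,\frac12))$, with arrows from $x$ to $x\pm(\frac12,\frac12)$ if $x\in\Z^2$, and to $x\pm(\frac12,-\frac12)$ otherwise.
\end{description}
Both graphs are invariant under the translations $\tau_z$, $z\in\Z^2$, and under exchange of the two coordinates. Put $V_0=V\cap[0,1)^2$.

A {\it height function} is a map $h:V\to\R$ with $h(y)-h(x)\in\{1/q,1/q-1\}$ for every arrow $x\to y$. In the second case the arrow is {\it occupied}. Each face has exactly one occupied arrow. Erasing these arrows gives a tiling $\eta$, which determines $h$ up to a constant. A function $f$ of $\eta$ is {\it local} if it depends on finitely many arrows. We write $f_z=f\circ\tau_{-z}$.

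A site $x$ is {\it raisable} if $h+1_x$ is a height function, that is, if all arrows entering $x$ are occupied. It is {\it lowerable} if $h-1_x$ is a height function, that is, if all arrows leaving $x$ are occupied. Let $\eta^x$ be the result of whichever operation is possible, with $\eta^x=\eta$ if neither is, and put
\[
\nabla_xf(\eta)=f(\eta^x)-f(\eta).
\]
Two adjacent sites are never both raisable or both lowerable. Call two sites {\it distant} if they are neither equal nor adjacent. Flips at distant sites commute.

We will use a standard connectivity property: {\it two height functions $g,g'$ which differ at finitely many sites are joined by flips at those sites.} Indeed, suppose that $\max(g'-g)>0$, and among the maximizers choose $x$ with the least value of $g$. If an arrow $y\to x$ were unoccupied for $g$, then $y$ would be a maximizer with $g(y)<g(x)$. So $x$ is raisable for $g$, and induction on $\sum|g'-g|$ applies.

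\subsection{Gibbs Measures and Spectral Projections}

Let $\dist(x,y)$ be $1/q$ times the length of a shortest directed path from $x$ to $y$. A slope $\rho\in\R^2$ is {\it non-extremal} if $\rho\cdot x\le\dist(0,x)-\varepsilon|x|$ on $\Z^2$ for some $\varepsilon>0$. We fix such a slope.

There is a unique translation-ergodic measure $\bP$ on tilings with $\E[h(x)-h(0)]=\rho\cdot x$, $x\in\Z^2$, whose conditional laws in finite regions are uniform \cite{She05,KOS06}. Every flip preserves $\bP$. The ergodic theorem and the Lipschitz property give $h(x)-\rho\cdot x=o(|x|)$ almost surely.

For $x\in\Z^2$ the increment $h(x+e_1)-h(x)$ has two possible values, which differ by one. Put a particle at $x$ when it takes the larger value, and let $n(x)\in\{0,1\}$ be the occupation number. These particles are the positions of the noncolliding paths, indexed by $x_2$. They form a determinantal process with kernel
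\begin{equation}
K(x,y)=\begin{cases}
\displaystyle\int_{-\theta}^{\theta}
e^{i\varphi(y_1-x_1)}T(\varphi)^{x_2-y_2}\frac{d\varphi}{2\pi}&\text{if }x_2\le y_2,\\[3mm]
\displaystyle-\int_{\theta}^{2\pi-\theta}
e^{i\varphi(y_1-x_1)}T(\varphi)^{x_2-y_2}\frac{d\varphi}{2\pi}&\text{if }x_2>y_2 .
\end{cases}
\label{kernel}
\end{equation}
Here $T(\varphi)=1+\alpha e^{i\varphi}$ for lozenges and $T(\varphi)=(1+\alpha e^{i\varphi})/(1-\alpha e^{i\varphi})$ for dominoes. The parameters $\alpha>0$ and $\theta\in(0,\pi)$ are determined by $\rho$. This is the inverse Kasteleyn formula of \cite{KOS06} after one integration; see also \cite{OR03,BS10}. It is a lattice version of the kernels in \cite[Section 6]{KT07}, with the projection onto the arc where $|T|$ is largest.

Let $\gamma=T'(\theta)/T(\theta)$. Then ${\rm Re}\,\gamma<0$, and we define the positive definite quadratic form
\begin{equation}
\sigma(k)=\sum_{i,j}\sigma_{ij}k_ik_j=\frac{\pi|\gamma k_1+ik_2|^2}{|{\rm Re}\,\gamma|}.
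\label{sigma}
\end{equation}
For a rapidly decreasing $a:\Z^2\to\R$ put $\hat a(k)=\sum_ze^{-ik\cdot z}a(z)$. If $\hat a(0)=0$, then $h(a)=\sum_za(z)h(z)$ is a function of the tiling. Integrals in $k$ are over $[-\pi,\pi]^2$.

\begin{lem}\label{lem:static}
There is a function $S\ge0$ with $\int|k|^2S(k)dk<\infty$ such that
\begin{equation}
{\rm Var}\,h(a)=\int|\hat a(k)|^2S(k)\frac{dk}{(2\pi)^2},
\qquad \lim_{k\to0}\sigma(k)S(k)=1 .
\label{static}
\end{equation}
\end{lem}
\pf
By (\ref{kernel}), for $x_2\ge0$,
\[
{\rm Cov}(n(x),n(0))=\int_{-\theta}^{\theta}\frac{d\varphi}{2\pi}
\int_{\theta}^{2\pi-\theta}\frac{d\varphi'}{2\pi}\,
e^{i(\varphi-\varphi')x_1}\Big(\frac{T(\varphi')}{T(\varphi)}\Big)^{x_2}.
\]
The ratio has modulus less than one, so summation over $x_2$ produces a Poisson kernel. Hence $n$ has the spectral density
\[
S_n(k)=\int\frac{1-|w|^2}{|1-we^{ik_2}|^2}\frac{d\varphi}{2\pi},
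\qquad w=\frac{T(\varphi+k_1)}{T(\varphi)} .
\]
The integral is over those $\varphi$ in the arc $(-\theta,\theta)$ for which $\varphi+k_1$ is outside it. By exchange of coordinates, the increments in direction $e_2$ also have a spectral density. The variance formula and the integrability follow, with $S=S_n/|1-e^{ik_1}|^2$.

For small $k_1>0$ the domain of integration is $(\theta-k_1,\theta)$, and there $w=1+\gamma k_1+O(k_1^2)$. This gives $\sigma(k)S(k)=1+O(|k|)$. The function $S$ is even, and on the null set $\{k_1=0\}$ we put $S=1/\sigma$.
\qed

\subsection{Glauber Dynamics}

Let $c_x$, $x\in V$, be positive local functions with
\begin{equation}
c_{x+z}=c_x\circ\tau_{-z}\quad(z\in\Z^2),\qquad c_x(\eta^x)=c_x(\eta).
\label{rates}
\end{equation}
The Glauber dynamics is the Markov process with generator $L_c=\sum_xc_x\nabla_x$. It is reversible with respect to $\bP$. As for every spin system with bounded rates of finite range, the local functions form a core for the generator in $L^2(\bP)$ \cite[Sections I.3 and IV.4]{Lig85}.

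We start the process from $\bP$ with $h_0(0)=0$, and let $h_t(x)$ change by $\pm1$ at each flip of $x$. In Sections 3 and 4 we take $c\equiv1$ and write $L$ and $P_t=e^{tL}$.

\section{EFFECTIVE HAMILTONIAN OF A MARKED FLIP}

\subsection{Cancellation of Signs}

A {\it marked tiling} is a pair $\xi=(\eta,x)$ with $x$ raisable in $\eta$. Let $\fM$ be the set of marked tilings, and let $\nu$ be the restriction to $\fM$ of the product of $\bP$ and counting measure.

A {\it form} is an element $\omega$ of $L^2(\fM,\nu)$. We extend it antisymmetrically: $\omega_x(\eta)$ is $\omega(\eta,x)$ if $x$ is raisable, $-\omega(\eta^x,x)$ if $x$ is lowerable, and $0$ otherwise. Then $\|\omega\|^2=\frac12\sum_x\E|\omega_x|^2$. A form is {\it local} if the $\omega_x$ are local and only finitely many are nonzero. Let $d$ be the closure of the operator $(df)_x=\nabla_xf$ on local functions. Then
\[
d^*\omega=-\sum_x\omega_x\quad\text{whenever }\sum_x\|\omega_x\|<\infty,
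\qquad L_c=-d^*c\,d ,
\]
where $c$ multiplies $\omega_x$ by $c_x$.

For a local form and distant sites $x,y$, put $C_{xy}\omega=\nabla_x\omega_y-\nabla_y\omega_x$. Define the local form $B\omega$ by $(B\omega)_x=\sum_yC_{xy}\omega$, the sum being over sites distant from $x$. The function $C_{xy}\omega$ changes sign under each of the two flips and under exchange of $x$ and $y$. Therefore
\[
\langle B\omega,\omega'\rangle
=\frac18\sum_{x,y\ {\rm distant}}\E\big[C_{xy}\omega\,\overline{C_{xy}\omega'}\big].
\]
Since $C_{xy}df=0$, we have $B\ge0$, $Bd=0$ and $d^*B=0$. We define the effective Hamiltonian
\begin{equation}
\cH=dd^*+B\ge0 .
\label{hodge}
\end{equation}
This is a combinatorial Hodge Laplacian. For Bochner formulas of this type see \cite{For03,BCDP06}.

We introduce two kinds of {\it moves} of a marked tiling $(\eta,x)$. A {\it distant flip} leads to $(\eta^y,x)$, where $y$ is distant from $x$. A {\it step} hands the mark to an adjacent site $y$. It leads to $(\eta^x,y)$ if $y$ is raisable in $\eta^x$, and to $(\eta^y,y)$ if $y$ is lowerable in $\eta$. These two kinds of steps are inverse to each other. Let $L^\circ$ be the generator of distant flips at unit rate. Let $A\omega(\xi)$ be the sum of $\omega$ over the endpoints of the steps from $\xi$.

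\begin{prop}\label{prop:H}
On local forms,
\begin{equation}
\cH=-L^\circ+2-A .
\label{H}
\end{equation}
This operator is essentially self-adjoint. For $F$ in the domain of $d$ and $\lambda,t>0$,
\begin{equation}
d(\lambda-L)^{-1}F=(\lambda+\cH)^{-1}dF,\qquad dP_tF=e^{-t\cH}dF .
\label{intertwine}
\end{equation}
\end{prop}
\pf
Let $x$ be raisable in $\eta$, and consider the terms of $(dd^*\omega)_x=-\sum_y\nabla_x\omega_y$. The term $y=x$ is $2\omega_x$. A distant $y$ contributes $-\nabla_y\omega_x$ once $C_{xy}\omega$ is added. An adjacent $y$ is not raisable in $\eta$ and not lowerable in $\eta^x$. It therefore contributes $-\omega(\eta^x,y)-\omega(\eta^y,y)$, where undefined terms are omitted. This proves (\ref{H}).

The operator $L^\circ$ is a direct sum, over the position of the mark, of generators of reversible spin systems. The operator $A$ is bounded and symmetric. Hence the local forms are a core.

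For local $\omega$ we have $d^*\cH\omega=-Ld^*\omega$. With $G=(\lambda-L)^{-1}F$ it follows that
\[
\langle dG,(\lambda+\cH)\omega\rangle
=\langle G,(\lambda-L)d^*\omega\rangle=\langle dF,\omega\rangle .
\]
This is the first identity in (\ref{intertwine}). The second follows by iterating resolvents, since $d$ is closed.
\qed

All off-diagonal entries of (\ref{H}) are nonpositive, so $e^{-t\cH}$ preserves positivity.

\subsection{Fourier Decomposition}

Let $\fM_0$ be the set of marked tilings with mark in $V_0$, and put $\fH=L^2(\fM_0,\nu)$. Let $\one\in\fH$ be the indicator that the mark is at the origin.

A move from $\xi\in\fM_0$ ends at $\tau_\delta\xi'$ for a unique $\xi'\in\fM_0$ and $\delta\in\Z^2$. Let $J$ be the measure on triples $(\xi,\xi',\delta)$ given by $\nu(d\xi)$ and counting measure on the moves. Flips and translations preserve $\bP$, so $J$ is invariant under $(\xi,\xi',\delta)\mapsto(\xi',\xi,-\delta)$. Under an integral we write $u=u(\xi)$ and $u'=u(\xi')$.

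The transform $\hat\omega(k,\xi)=\sum_ze^{-ik\cdot z}\omega(\tau_z\xi)$ decomposes $\cH$ into operators $\cH(k)=-L^\circ+2-A(k)$ on $\fH$. In $A(k)$ each step carries the factor $e^{ik\cdot\delta}$. The quadratic form of $\cH(k)$ is
\begin{equation}
Q_k(u,v)=\frac12\int\partial_ku\,\overline{\partial_kv}\,dJ+\int Uu\bar v\,d\nu,
\qquad \partial_ku=e^{ik\cdot\delta}u'-u ,
\label{Q}
\end{equation}
where $U(\xi)$ is $2$ minus the number of steps from $\xi$. Its domain consists of all $u\in\fH$ with $\partial_0u\in L^2(J)$. Indeed, this maximal form is closed, and its operator extends the essentially self-adjoint one on local functions.

We have $\|\cH(k)-\cH(k')\|\le C|k-k'|$. Hence (\ref{hodge}) gives $\cH(k)\ge0$ for every $k$. Expanding in powers of $A(k)$ shows that
\begin{equation}
|e^{-t\cH(k)}u|\le e^{-t\cH(0)}|u| .
\label{dom}
\end{equation}

The transform of $d\,h(a)$ is $\hat a(k)\one$. By (\ref{static}) and (\ref{intertwine}),
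\[
{\rm Cov}(h_t(a),h_0(a))=\int|\hat a(k)|^2S(k,t)\frac{dk}{(2\pi)^2},
\]
where
\begin{equation}
S(k,t)=S(k)-\int_0^t\langle e^{-s\cH(k)}\one,\one\rangle\,ds .
\label{Skt}
\end{equation}
By reversibility, for almost every $k$ we have $S(k,t)\ge0$ for all $t\ge0$.

\subsection{The Positive Harmonic Function}

\begin{lem}\label{lem:irr}
Let $E\subset\fM_0$ be measurable, with $J(\xi\in E,\ \xi'\notin E)=0$. Then $E$ or its complement is $\nu$-null.
\end{lem}
\pf
We show that, for almost every $\eta$, any two marked tilings $(\eta,x)$ and $(\eta,x')$ are joined by finitely many moves. This suffices. Flips preserve null sets, so membership in the periodic extension of $E$ then depends almost surely on $\eta$ alone, and ergodicity applies.

Fix a height function $h$ of $\eta$. A {\it modification} is a height function equal to $h$ outside a finite set. Let $g$ be any height function with $g-h$ integer-valued, and let $\Lambda\subset V$ be finite. Put
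\[
g^+(x)=\min_{y\in\Lambda}\{g(y)+\dist(y,x)\},\qquad
g^-(x)=\max_{y\in\Lambda}\{g(y)-\dist(x,y)\}.
\]
The slope is non-extremal, so $g^-\le h\le g^+$ outside a finite set. Thus $\min(g^+,\max(g^-,h))$ is a modification which agrees with $g$ on $\Lambda$.

Give a marked modification $(g,x)$ the label $(x,g(x))$. Two marked modifications with the same label agree at $x$ and at its neighbors. By Section 2.1 they are joined by distant flips.

Now take an arrow $x\to y$ and $b\in h(x)+\Z$, and put $g(z)=b+1+1/q-\dist(z,y)$. All arrows leaving $y$ are occupied for $g$. So are all arrows leaving $x$, except $x\to y$. We can therefore lower first $y$ and then $x$. Realizing this pattern in a modification, we obtain a step between the labels $(y,b+1/q)$ and $(x,b)$. Going around a face then joins $(x,b)$ to $(x,b+1)$. Hence all labels are joined.
\qed

Define
\begin{equation}
m=\lim_{t\to\infty}e^{-t\cH(0)}\one,\qquad \mu=\|m\|^2=\langle m,\one\rangle .
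\label{m}
\end{equation}
Thus $m$ is the orthogonal projection of $\one$ onto $\ker\cH(0)$. It plays the role of the Vandermonde determinant, which arises in \cite[Section 3]{KT07} from the survival probability at large times. We do not yet know that $m\ne0$.

\begin{prop}\label{prop:PF}
Either $\ker\cH(0)=\{0\}$, or $m>0$ almost everywhere and $m$ spans $\ker\cH(0)$.
\end{prop}
\pf
Let $u$ be a real element of the kernel. Then $0\le Q_0(|u|,|u|)\le Q_0(u,u)=0$. So $|u|$ lies in the kernel, and hence so do the positive and negative parts of $u$.

Now let $u\ge0$ lie in the kernel, and put $v=\varepsilon/(\varepsilon+u)$. In the equation $Q_0(u,v)=0$ the potential term is $O(\varepsilon)$, while $\partial_0u\,\partial_0v\le0$. Letting $\varepsilon\to0$ and using Fatou's lemma, we find $\int1_{\{u=0\}}u'\,dJ=0$. By Lemma \ref{lem:irr}, either $u=0$ or $u>0$ almost everywhere.

Every nonzero real element of the kernel therefore has a strict sign. Two such elements cannot be orthogonal, and none is orthogonal to $\one$.
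\qed

\subsection{The $h$-Transform and Its Diffusive Limit}

Suppose that $m>0$, and put $dJ_m=mm'dJ$. The set of steps has finite $J_m$-measure. Let ${\cal B}$ be the algebra of bounded functions $g$ on $\fM_0$ with $\partial_0g\in L^2(J_m)$. The inequality
\[
\big|\partial_0(mg)-\sqrt{mm'}\,\partial_0g\big|\le\|g\|_\infty|\partial_0m|
\]
shows that a bounded $g$ lies in ${\cal B}$ exactly when $mg$ lies in the domain of (\ref{Q}). For $g,\chi\in{\cal B}$, direct expansion gives
\[
\partial_k(mg)\,\overline{\partial_k(m\chi)}
=mm'\,\partial_kg\,\overline{\partial_k\chi}+\partial_0(mg\bar\chi)\,\partial_0m .
\]
Since $Q_0(mg\bar\chi,m)=0$, we obtain
\begin{equation}
Q_k(mg,m\chi)=\frac12\int\partial_kg\,\overline{\partial_k\chi}\,dJ_m .
\label{doob}
\end{equation}
This is the $h$-transform by $m$. The potential has disappeared, and each move now has rate $m'/m$.

Let $\Pi$ be the orthogonal projection of $L^2(J_m)$ onto $(\partial_0{\cal B})^\perp$. Define the quadratic form
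\[
D(p)=\frac1{2\mu}\|\Pi(p\cdot\delta)\|^2_{L^2(J_m)},\qquad p\in\R^2 .
\]
If $m=0$ we put $D=0$. The next statement is a central limit theorem of Kipnis--Varadhan type \cite{KV86} for the mark. We prove it directly.

\begin{prop}\label{prop:hom}
Let $\varepsilon\to0$ and $k/\varepsilon\to p\in\R^2$. For every continuous function $\beta$ on $[0,\infty)$ vanishing at infinity,
\[
\beta\big(\varepsilon^{-2}\cH(k)\big)\one\longrightarrow\beta(D(p))\,m\quad\text{in }\fH .
\]
\end{prop}
\pf
Fix $\lambda>0$ and put $R=(\lambda+\varepsilon^{-2}\cH(k))^{-1}$. For $u$ in the domain of $\cH(0)$,
\[
\|R\,\cH(0)u\|\le(\varepsilon^2+C|k|/\lambda)\|u\| .
\]
Hence $R\to0$ strongly on $m^\perp$, and so $\beta(\varepsilon^{-2}\cH(k))(\one-m)\to0$. It remains to treat the vector $m$ when $m>0$.

By (\ref{dom}), $Rm=mg$ with $|g|\le1/\lambda$. Put $\Xi=\varepsilon^{-1}\partial_kg$. By (\ref{doob}),
\begin{equation}
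\lambda\int g\bar\chi\,m^2d\nu+\frac1{2\varepsilon}\int\Xi\,\overline{\partial_k\chi}\,dJ_m
=\int\bar\chi\,m^2d\nu,\qquad\chi\in{\cal B}.
\label{weak}
\end{equation}
The choice $\chi=g$ shows that $\Xi$ is bounded in $L^2(J_m)$. Pass to a subsequence along which $\Xi$ converges weakly to some $\Xi_0$ and $g$ converges weakly-$*$ in $L^\infty$. The limit of $g$ is a constant $g_0$, because $\langle Rm,u\rangle\to0$ for $u\perp m$.

We have
\[
\Xi=\varepsilon^{-1}\partial_0g+\varepsilon^{-1}(e^{ik\cdot\delta}-1)g' .
\]
The last term is bounded and supported on the steps, and it converges weakly to $ig_0\,p\cdot\delta$. Thus $\Pi\Xi_0=ig_0\Pi(p\cdot\delta)$. Multiplying (\ref{weak}) by $\varepsilon$ and passing to the limit gives $\Pi\Xi_0=\Xi_0$. The choice $\chi=1$ in (\ref{weak}) now yields $\lambda g_0\mu+g_0\mu D(p)=\mu$.

We conclude that $\langle Rm,m\rangle\to\mu/(\lambda+D(p))$ for every $\lambda>0$. So the spectral measure of $m$ for $\varepsilon^{-2}\cH(k)$ converges weakly to a mass $\mu$ at the point $D(p)$. The assertion follows.
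\qed

\section{DISPERSION RELATION}

By (\ref{static}), (\ref{Skt}) and Proposition \ref{prop:hom}, if $k/\varepsilon\to p\ne0$, then
\begin{equation}
\varepsilon^2S(k,t/\varepsilon^2)\longrightarrow
\frac1{\sigma(p)}-\mu\int_0^te^{-sD(p)}ds .
\label{limit}
\end{equation}
The limit is nonnegative for all $t$, so
\begin{equation}
D(p)\ge\mu\,\sigma(p),\qquad p\in\R^2 .
\label{Dge}
\end{equation}
If $\mu=0$, or if this inequality were strict, part of the height field would stay frozen on the diffusive time scale. Since $D-\mu\sigma$ is a nonnegative quadratic form, it is enough to exclude this in two directions.

\subsection{An Identity from Interlacing}

The next lemma is a local form of the averaging property used in \cite{LRS01,Wil04}. The description by threads follows \cite{LT15}.

\begin{lem}\label{lem:flow}
There are a form $\Phi$ with $\sum_x\|\Phi_x\|<\infty$ and a function $G\in L^2(\bP)$ such that
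\begin{equation}
Z:=2h(0)-h(e_2)-h(-e_2)=d^*\Phi+G_{e_1}-G .
\label{flow}
\end{equation}
The same holds with $e_1$ and $e_2$ exchanged.
\end{lem}
\pf
A {\it thread} is one of the following directed paths $(x_n)_{n\in\Z}$. For lozenges, $x_n=ne_1$. For dominoes, it is the path $x_{2j}=je_1$, $x_{2j+1}=je_1+(\frac12,\frac12)$, or the negative of this path. Put $u_n=h(x_n)-n/q$.

Each of the two faces containing the arrow $x_n\to x_{n+1}$ is a cycle
\[
x_j\to\cdots\to x_{j+q-2}\to y\to x_j
\]
with one site $y$ off the thread. Attach to this face the number $h(y)-(j+q-1)/q$. Call it $l_n$ for the left face and $r_n$ for the right face. Both sequences are nonincreasing, because successive sites $y$ on one side are joined by a translate of the thread. Given the heights off the thread, the conditions on $u$ are exactly
\[
u_n\ge u_{n+1},\qquad u_n,u_{n+1}\in\{l_n,l_n+1\}\cap\{r_n,r_n+1\}\qquad(n\in\Z).
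\]

A {\it run} is a maximal interval $I$ of indices on which $l_n$ and $r_n$ are equal to one constant, say $a$. By maximality and monotonicity, $u$ equals $a+1$ at the first site of a finite run and $a$ at its last site. So exactly one arrow of the run is occupied. Its index $b$ can take any value in $I$. If $b<\max I$, raising $x_{b+1}$ changes $b$ to $b+1$ and leaves all runs unchanged.

Let $I_n$ be the run containing $n$, or the empty set if there is none. If $|I_n|>\ell$, then within distance $\ell$ of $x_n$ there are at least $\ell/4-2$ consecutive sites of $\Z e_1$ which are all full or all empty. On this line (\ref{kernel}) is a Hermitian projection with diagonal $\theta/\pi\in(0,1)$. Hadamard's inequality, applied to $K$ and to $1-K$, shows that $|I_n|$ has an exponential tail.

Put $\zeta_n=u_n+u_{n+1}-l_n-r_n-1$. Outside the runs $u_n=u_{n+1}=\max(l_n,r_n)$, so $\zeta_n=0$. In a run $\zeta_n={\rm sgn}(b-n)$. Let
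\[
\bar\zeta_n=\frac1{|I_n|}\sum_{b'\in I_n}{\rm sgn}(b'-n),
\]
with $\bar\zeta_n=0$ outside the runs. Define a form $\Phi^n$ by
\[
\Phi^n(\eta,x_{b+1})=-\sum_{b'\in I_n,\ b'\le b}\big({\rm sgn}(b'-n)-\bar\zeta_n\big)
\]
when the occupied index $b$ of $I_n$ is less than $\max I_n$, and by $\Phi^n=0$ elsewhere. Telescoping gives $d^*\Phi^n=\zeta_n-\bar\zeta_n$. Also $|\Phi^n_x|\le2|I_n|$, and $\Phi^n_x=0$ if $|x-x_n|>|I_n|$. Hence $\sum_x\|\Phi^n_x\|<\infty$.

The $\bar\zeta_n$ sum to zero over each run. Thus $\bar\zeta_n=\Gamma^{n+1}-\Gamma^n$, where $\Gamma^n=\sum_{j\in I_n,\,j<n}\bar\zeta_j$ is bounded by $|I_n|$. Since $\Gamma^{q-2}$ is the translate of $\Gamma^0$ by $\pm e_1$, the sum of $\zeta_n$ over one period of the thread has the form of the right side of (\ref{flow}).

It remains to compare this sum with $Z$. Write $\equiv$ for equality up to a term $f_{e_1}-f$ with $f$ local. For lozenges,
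\[
\zeta_0=h(0)+h(e_1)-h(e_1+e_2)-h(-e_2)\equiv Z .
\]
For the first domino thread,
\begin{align*}
\zeta_0&=h(0,0)+h(\tfrac12,\tfrac12)-h(\tfrac12,-\tfrac12)-h(0,1),\\
\zeta_1&=h(1,0)+h(\tfrac12,\tfrac12)-h(\tfrac12,-\tfrac12)-h(1,1)\equiv\zeta_0 .
\end{align*}
For the second thread all arguments change sign. The sum of these four quantities is $\equiv2Z$. This proves (\ref{flow}). The last assertion follows by exchanging the coordinates.
\qed

\subsection{Identification of the Diffusion Matrix}

\begin{thm}\label{thm:disp}
For unit rates, $\mu>0$ and $D=\mu\sigma$. Consequently, if $\varepsilon\to0$ and $k/\varepsilon\to p\ne0$, then for every $t\ge0$
\begin{equation}
\varepsilon^2S(k,t/\varepsilon^2)\longrightarrow\frac{e^{-\mu\sigma(p)t}}{\sigma(p)} .
\label{disp}
\end{equation}
\end{thm}
\pf
Multiply the translates of (\ref{flow}) by a finitely supported $a(z)$, sum over $z$, and apply $P_t$. Translates of a single component of $\Phi$ are orthogonal, so
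\[
\Big\|\sum_za(z)\,\Phi\circ\tau_{-z}\Big\|\le C\|a\|_{\ell^2}.
\]
By the spectral theorem $\|P_td^*\|^2\le1/t$. Since $a$ is arbitrary, we obtain the inequality of measures
\[
(2-2\cos k_2)^2S(k,2t)\,dk\le\frac Ct\,dk+Ck_1^2\,\varsigma(dk),
\]
where $\varsigma$ is the spectral measure of the field $(G_z)$. This measure is finite.

Average over the rectangle $|k_1|\le n^{-4}$, $1/n\le k_2\le2/n$, with $t=t_0n^2$. The last term contributes $O(n^{-3})$. Hence the rectangle contains a point $k^{(n)}$ with
\[
n^{-2}S(k^{(n)},2t_0n^2)\le C/t_0+C/n .
\]
Along a subsequence, $nk^{(n)}\to se_2$ for some $s\in[1,2]$. By (\ref{limit}) and homogeneity,
\[
\frac1{\sigma(e_2)}\le\mu\int_0^{8t_0}e^{-vD(e_2)}dv+\frac{4C}{t_0}.
\]
Letting $t_0\to\infty$ gives $\mu>0$ and $D(e_2)\le\mu\sigma(e_2)$. In the same way $D(e_1)\le\mu\sigma(e_1)$.

By (\ref{Dge}), the matrix of $D-\mu\sigma$ is nonnegative definite, and we have shown that its diagonal vanishes. So it is zero, and (\ref{limit}) becomes (\ref{disp}).
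\qed

\noindent{\bf Remark 1.}\quad
In the language of the quantum dimer model, (\ref{disp}) says that the spectral weight of the height mode $k$ concentrates, as $k\to0$, at the single energy $\mu\sigma(k)$. For lozenges the single-mode approximation would replace $\mu$ by $\|\one\|^2=\bP(0\text{ is raisable})$. This is strictly too large. Indeed, $\cH(0)\one=U$, and the pattern in the proof of Lemma \ref{lem:irr} admits at least three steps, so $m\ne\one$.

\section{SCALING LIMIT}

\subsection{The Limit Theorem}

We return to general rates satisfying (\ref{rates}). The Green--Kubo mobility is
\begin{equation}
\mu_c=\inf_{f\ {\rm local}}\ \frac12\sum_{x\in V_0}
\E\Big[c_x\Big(\sum_{z\in\Z^2}\nabla_x\big(h(z)+f_z\big)\Big)^2\Big].
\label{GK}
\end{equation}
Here $\nabla_xh(z)$ is the change of $h(z)$ under the flip at $x$, so the inner sum is finite. For a real Schwartz function $\phi$ on $\R^2$ with $\int\phi=0$, put $\hat\phi(p)=\int e^{-ip\cdot x}\phi(x)dx$ and
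\[
X^N_t(\phi)=\frac1{N^2}\sum_{z\in\Z^2}\phi(z/N)\big(h_{N^2t}(z)-\rho\cdot z\big).
\]

\begin{thm}\label{thm:main}
Consider the stationary Glauber dynamics of lozenge or domino tilings, with any non-extremal slope and any positive local rates satisfying (\ref{rates}).
\begin{description}
\item{\rm(i)}\quad The mobility $\mu_c$ is positive. For unit rates it equals the constant $\mu$ of (\ref{m}).
\item{\rm(ii)}\quad For any finite family of test functions $\phi$ as above, the processes $(X^N_t(\phi))_{t\ge0}$ converge jointly in law, in the Skorokhod topology, as $N\to\infty$. The limit is the continuous centered Gaussian process with covariance
\begin{equation}
\E[X_t(\phi)X_s(\psi)]=\int_{\R^2}\hat\phi(p)\overline{\hat\psi(p)}\,
\frac{e^{-\mu_c\sigma(p)|t-s|}}{\sigma(p)}\frac{dp}{(2\pi)^2},
\label{cov}
\end{equation}
where $\sigma$ is given by (\ref{sigma}). This is the stationary solution of (\ref{EW}) with mobility $\mu_c$.
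\end{description}
\end{thm}

For the proof, let $\cD$ be the set of real Schwartz functions whose Fourier transforms have compact support in $\R^2\setminus\{0\}$. We let $\sigma$ act on $\cD$ as a Fourier multiplier. For $\psi\in\cD$ and large $N$, the coefficients $N^{-2}\psi(z/N)$ have transform $\hat\psi(Nk)$. Thus $X^N(\psi)$, without a time index, is a centered function of the tiling. For $u\in\fH$ define the form $[\psi u]$ by
\[
[\psi u](\tau_z\xi)=N^{-1}\psi(z/N)u(\xi),\qquad\xi\in\fM_0,\ z\in\Z^2 .
\]
For large $N$ we have $\|[\psi u]\|=\|\psi\|_{L^2}\|u\|$ and $Nd\,X^N(\psi)=[\psi\one]$. The sign $\simeq$ will mean that the difference tends to zero in $L^2$ as $N\to\infty$.

\subsection{Decomposition of Forms}

\begin{lem}\label{lem:unit}
For $\psi\in\cD$ there are forms $\Psi_N$ in the domain of $d^*$ with
\[
\Psi_N\simeq[\psi m],\qquad Nd^*\Psi_N\simeq\mu X^N(\sigma\psi).
\]
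\end{lem}
\pf
Put $\phi=(1+\mu\sigma)\psi$, $F=(1-N^2L)^{-1}X^N(\phi)$ and $\Psi_N=NdF$. By (\ref{intertwine}), $\Psi_N=(1+N^2\cH)^{-1}[\phi\one]$. Proposition \ref{prop:hom}, Theorem \ref{thm:disp} and dominated convergence in $p=Nk$ give $\Psi_N\simeq[\psi m]$.

Expanding the square and using (\ref{disp}), we also find $P_{N^2t}X^N(\phi)\simeq X^N(e^{-\mu\sigma t}\phi)$. Integration against $e^{-t}dt$ gives $F\simeq X^N(\psi)$. Therefore $Nd^*\Psi_N=X^N(\phi)-F\simeq\mu X^N(\sigma\psi)$.
\qed

For a local form $\omega$ define $\omega^\sharp\in\fH$ by $\omega^\sharp(\xi)=\sum_z\omega(\tau_z\xi)$. Since $\psi$ is smooth,
\begin{equation}
N^{-1}\sum_z\psi(z/N)\,\omega\circ\tau_{-z}\simeq[\psi\,\omega^\sharp].
\label{per}
\end{equation}
For a local function $f$ put $f^N=N^{-2}\sum_z\psi(z/N)f_z$. By the ergodic theorem, the condition $\int\psi=0$, and (\ref{per}),
\begin{equation}
f^N\simeq0,\qquad Ndf^N\simeq[\psi\,(df)^\sharp].
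\label{corr}
\end{equation}
Let ${\cal E}\subset\fH$ be the closure of the vectors $(df)^\sharp$ with $f$ local. Let ${\cal C}$ be the closure of the vectors $(B\omega)^\sharp$ with $\omega$ local.

\begin{lem}\label{lem:dec}
There is an orthogonal decomposition $\fH=\mathbb{C}m\oplus{\cal E}\oplus{\cal C}$, and $m\in\one+{\cal E}$.
\end{lem}
\pf
From $d^*B=0$ we get ${\cal E}\perp{\cal C}$. We also get $\one\perp{\cal C}$, because on any finite set of sites the periodic extension of $\one$ agrees with some $d\,h(a)$.

Regard a local $u\in\fH$ as a form supported on $\fM_0$. Then $\cH(0)u=(dd^*u)^\sharp+(Bu)^\sharp$. These vectors are dense in $m^\perp$ by Proposition \ref{prop:PF}. Hence $({\cal E}\oplus{\cal C})^\perp\subset\mathbb{C}m$.

Next, Lemma \ref{lem:unit} and (\ref{corr}) give
\[
\|\psi\|_{L^2}^2\langle m,(df)^\sharp\rangle
=\lim_N\langle\Psi_N,Ndf^N\rangle=\lim_N\langle Nd^*\Psi_N,f^N\rangle=0 ,
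\]
so $m\perp{\cal E}$. The projection of $\one$ onto ${\cal E}^\perp$ is orthogonal to ${\cal C}$, and is therefore a multiple of $m$. Its inner product with $m$ is $\langle\one,m\rangle=\|m\|^2$, so it equals $m$. This proves both assertions.
\qed

\noindent{\bf Remark 2.}\quad
Lemma \ref{lem:dec} is the counterpart of the decomposition of closed forms in Varadhan's non-gradient method \cite{Var93}. There it is derived from a sharp spectral gap estimate. Here it comes from the uniqueness of the positive harmonic function.
\medskip

Formula (\ref{GK}) says that $\mu_c$ is the minimum of $\langle cu,u\rangle$ over $u\in\one+{\cal E}$. By Lemma \ref{lem:dec} this minimum is $\mu$ for $c\equiv1$, and it is at least $\mu\min c>0$ in general. This proves Theorem \ref{thm:main} (i).

Let $m_c$ be the minimizer. Then $cm_c\perp{\cal E}$ and $m_c-m\in{\cal E}$, so $\langle cm_c,m\rangle=\mu_c$. Hence
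\begin{equation}
cm_c-\frac{\mu_c}{\mu}\,m\in{\cal C}.
\label{cycle}
\end{equation}

\begin{prop}\label{prop:FD}
For $\psi\in\cD$ there are functions $F_N$ in the domain of $L_c$ with
\[
F_N\simeq X^N(\psi),\qquad NdF_N\simeq[\psi m_c],\qquad
N^2L_cF_N\simeq-\mu_cX^N(\sigma\psi).
\]
\end{prop}
\pf
Approximate $m_c-\one$ by vectors $(df)^\sharp$, and add $f^N$ to $X^N(\psi)$. By (\ref{corr}) and a diagonal choice we obtain functions $G_N$ with
\[
G_N\simeq X^N(\psi),\qquad NdG_N\simeq[\psi m_c].
\]
Likewise approximate the vector (\ref{cycle}) by vectors $(B\omega)^\sharp$, and add the corresponding sums (\ref{per}) to $(\mu_c/\mu)\Psi_N$. These sums are annihilated by $d^*$. We obtain forms $\Theta_N$ with
\[
\Theta_N\simeq[\psi\,cm_c],\qquad Nd^*\Theta_N\simeq\mu_cX^N(\sigma\psi).
\]

Put $\phi=(1+\mu_c\sigma)\psi$, $F_N=(1-N^2L_c)^{-1}X^N(\phi)$ and $Y=F_N-G_N$. Then
\begin{align*}
\|Y\|^2+\|c^{1/2}NdY\|^2
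&=\langle X^N(\phi)-G_N-Nd^*\Theta_N,\,Y\rangle\\
&\quad+\langle\Theta_N-cNdG_N,\,NdY\rangle .
\end{align*}
The first entry of each inner product tends to zero in norm. Hence $Y\simeq0$ and $NdY\simeq0$. The last assertion follows from $N^2L_cF_N=F_N-X^N(\phi)$.
\qed

\subsection{Gaussian Limit and Tightness}

\noindent{\it Proof of Theorem \ref{thm:main} (ii).}\quad
Extend the stationary process to negative times. Let $M^N(\psi)$ be the compensated sum of jumps which assigns the value $N^{-1}[\psi m_c]_x(\eta)$ to a flip at $x$ from $\eta$, with time speeded up by $N^2$. The Dynkin martingale of $F_N$ is the same sum with the values $\nabla_xF_N(\eta)$. Proposition \ref{prop:FD} and stationarity therefore give, for $\psi\in\cD$,
\begin{equation}
X^N_t(\psi)-X^N_s(\psi)+\mu_c\int_s^tX^N_v(\sigma\psi)\,dv\simeq M^N_t(\psi)-M^N_s(\psi).
\label{mart}
\end{equation}

Put $\kappa=\sum_{x\in V_0}c_x(m_c)_x^2$. This function is integrable, with mean $2\mu_c$. The predictable bracket of $M^N(\psi)$ grows at the rate $N^{-2}\sum_z\psi(z/N)^2\kappa_z$. By the ergodic theorem this rate tends in $L^1(\bP)$ to $2\mu_c\|\psi\|_{L^2}^2$. The jumps are bounded by $CN^{-2}$ times translates of $|m_c|$, so $m_c\in\fH$ gives the Lindeberg condition. By the martingale central limit theorem \cite[Chapter VIII]{JS03}, for fixed $s_0<\cdots<s_n$ and $\psi_j\in\cD$, the sum
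\begin{equation}
\sum_{j=1}^n\big(M^N_{s_j}(\psi_j)-M^N_{s_{j-1}}(\psi_j)\big)
\label{sum}
\end{equation}
converges to a centered Gaussian variable of variance $2\mu_c\sum_j(s_j-s_{j-1})\|\psi_j\|_{L^2}^2$.

Consider a finite sum $\sum_iX^N_{t_i}(\phi_i)$ with $\phi_i\in\cD$, and put
\[
\psi(s)=\sum_i1_{\{s\le t_i\}}e^{-\mu_c\sigma(t_i-s)}\phi_i .
\]
Take a partition $(s_j)$ of $[s_0,\max_it_i]$, of mesh $\Delta$, which contains the $t_i$. Apply (\ref{mart}) on each of its intervals with $\psi_j=\psi(s_j)$. Reversibility gives
\[
\|X^N_v(\psi)-X^N_s(\psi)\|^2\le C|v-s|\,\|\psi\|^2_{L^2},
\]
so the integrand in (\ref{mart}) may be frozen at the left endpoint. Summing by parts, we find that $\sum_iX^N_{t_i}(\phi_i)$ equals (\ref{sum}) plus $X^N_{s_0}(\psi(s_0))$, up to an error of $L^2$-norm at most $C(s_0)\Delta^{1/2}+o(1)$.

By (\ref{static}), the limiting variance of $X^N_{s_0}(\psi(s_0))$ tends to zero as $s_0\to-\infty$. Let $N\to\infty$, then $\Delta\to0$, and then $s_0\to-\infty$. It follows that $\sum_iX^N_{t_i}(\phi_i)$ converges to a centered Gaussian variable of variance $2\mu_c\int_\R\|\psi(s)\|^2_{L^2}ds$. By Plancherel's formula this is the variance prescribed by (\ref{cov}).

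Now let $\phi$ be any Schwartz function with $\int\phi=0$. By Poisson summation, $N^{-2}\sum_z\phi(z/N)$ decays faster than every power of $N$. Subtracting it from the coefficient at $z=0$ changes $X^N_t(\phi)$ negligibly, uniformly on bounded time intervals, and makes it a function of the tiling. By Lemma \ref{lem:static} its variance tends to $(2\pi)^{-2}\int|\hat\phi|^2\sigma^{-1}dp$. The set $\cD$ is dense for this norm, so the finite-dimensional distributions converge for all the stated test functions.

For tightness we use the forward--backward decomposition of Lyons and Zheng \cite{LZ88}. On an interval $[0,t_0]$, reversibility gives
\[
X^N_t(\phi)-X^N_0(\phi)=\tfrac12\big({\cal M}_t+{\cal M}^*_{t_0-t}-{\cal M}^*_{t_0}\big).
\]
Here ${\cal M}$ and ${\cal M}^*$ are the Dynkin martingales of $X^N(\phi)$ for the process and for its time reversal. Their jumps are $O(N^{-2})$, and their brackets grow at a rate bounded by a constant. Both are therefore tight with continuous limit points, and so is $X^N(\phi)$.
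\qed

\section{CONCLUDING REMARKS}

Several questions are left open by the above argument.
\begin{description}
\item{(1)}\quad The positivity in Proposition \ref{prop:H} comes from the order structure of height functions, which every planar bipartite dimer model shares. Lemma \ref{lem:flow} uses a special property of the two lattices considered here. A substitute for it is the main missing ingredient for the liquid phase of general periodic dimer models.
\item{(2)}\quad In a bounded domain the slope of the limit shape varies. One expects a version of (\ref{EW}) with variable coefficients in the liquid region. Our proof uses translation invariance and does not cover this case.
\item{(3)}\quad We have no closed formula for $m$ or $\mu$, and no rate of convergence. A rate would require control of the spectrum of $\cH(0)$ near zero.
\end{description}

\end{document}
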